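\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\pf}{\centerline{Proof:}\noindent}
\newcommand{\x}{{\bf x}}
\newcommand{\im}{{\rm Im}\,}

\begin{document}

\title{Doubly periodic Schr\"odinger operators with magnetic fields:
classification of the cases with a commuting operator of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find all Schr\"odinger operators in the plane, with real analytic doubly
periodic magnetic field $B\not\equiv0$ and potential $V$, which commute with a
nontrivial differential operator of any order. Either $B$ and $V$ depend on one
variable, or the operator belongs to the elliptic family associated with
Lie-applicable surfaces. The same holds for polynomial integrals of the
classical problem.
\end{abstract}

\section{Introduction}

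Let $H$ be a Schr\"odinger operator in the Euclidean plane,
$$
H=\pi_1^2+\pi_2^2+2V,\qquad \pi_j=p_j-a_j,\qquad p_j=-i\hbar\,\partial_j,
$$
whose magnetic field $B=\partial_1a_2-\partial_2a_1$ and potential $V$ are periodic
with respect to a lattice. An {\it integral} is a differential operator with smooth
coefficients which commutes with $H$. It is {\it nontrivial} if it is not a
polynomial in $H$. We allow $\hbar=0$, in which case integrals are first integrals
polynomial in the momenta.

In \cite{Fer} Ferapontov observed that the twistor equations of certain
Lie-applicable surfaces are eigenvalue equations for two commuting magnetic
operators. His case $c=0$ can be written as
\begin{equation}\label{F1}
\begin{array}{c}
B=b''(x)+c''(y),\\[1mm]
2V=2b''c+2bc''-b'^2-c'^2-\rho_2b^2-\rho_1c^2+\epsilon(b-c)+{\rm const},
\end{array}
\end{equation}
where
\begin{equation}\label{F2}
b''=\alpha b^2+\rho_1b+\delta_1,\qquad c''=-\alpha c^2+\rho_2c+\delta_2 .
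\end{equation}
In the gauge $(a_1,a_2)=(-c',b')$ the integral is
$p_2^2+2c'p_1+2bc''-\rho_1c^2-\epsilon c$. Real periodic solutions of (\ref{F2}) are
elliptic or trigonometric functions, and they give nonsingular doubly periodic
operators. The classical system is due to Dorizzi, Grammaticos, Ramani and
Winternitz \cite{DGRW}; for the quantum one see also \cite{BW}.

Operators which are integrable on a single energy level are plentiful \cite{DKN}.
Our main result is that on all levels at once there are no further genuinely
two-dimensional examples, whatever the order of the integral.

\begin{theorem}
Let $B\not\equiv0$ and $V$ be real-valued, real analytic and doubly periodic. Then
$H$ has a nontrivial integral if and only if, in suitable Cartesian coordinates,

\noindent (a) $B$ and $V$ depend on $x$ only, or

\noindent (b) $B$ and $V$ are given by (\ref{F1}), (\ref{F2}) with nonconstant
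periodic $b$ and $c$.

\noindent In particular, a nontrivial integral of any order implies one of order at
most two.
\end{theorem}

Nothing is assumed about the lattice, the flux, or the periodicity of the integral.

The papers \cite{DGRW}, \cite{Fer}, \cite{BW} deal with integrals of order two.
Higher orders have been studied, classically, when one of the two fields is absent.
For $V=0$ an integral on sufficiently many energy levels of a torus forces a linear
one \cite{Tai}, \cite{AV}, \cite{AVS}. For $B=0$ the analogous statement is Kozlov's
conjecture, proved for trigonometric polynomials in \cite{KT1} and for low degrees
in \cite{Bia}, \cite{DK}, \cite{Mir}; we do not treat that case. The family
(\ref{F1}) needs both fields, and so is invisible in these two settings.

In section 2 we show that $B$ and $V$ are built from finitely many functions of one
variable, which obey a cubic functional equation independent of the order of the
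integral. We then continue these functions to the complex domain. Their behaviour at
infinity is studied in sections 3 and 4, and their singularities in section 5. The
proof is completed in section 6. Two computations are placed in the Appendices. The
use of resonances, and the idea that neighbouring exponents cannot form an acute
angle, come from Kozlov and Treshchev \cite{KT1}, \cite{KT2}. The rescaling in
Appendix B is of Zalcman's type \cite{Zal}.

\section{The functional equation}

We identify operators with their Weyl symbols and put $\{f,g\}=\frac i\hbar[f,g]$.
For $\hbar=0$ this is the Poisson bracket $f_p\cdot g_{\x}-f_{\x}\cdot g_p$. Expand
$F=F_N+F_{N-1}+\dots$ into components homogeneous in $\pi$. The equation $\{H,F\}=R$
expresses $\pi\cdot\nabla F_k$ through $R$ and the higher components. For $R=0$ it
begins with
\begin{equation}\label{top}
\pi\cdot\nabla F_N=0,\qquad \pi\cdot\nabla F_{N-1}=B\,\partial_\theta F_N,\qquad
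\partial_\theta=\pi_1\partial_{\pi_2}-\pi_2\partial_{\pi_1}.
\end{equation}
By the standard prolongation of the Killing equation, all derivatives of $F_k$ of
order $k+1$ are linear combinations of derivatives of the coefficients of
$\pi\cdot\nabla F_k$. We use the following consequences freely. The solution $F$ is
determined by $R$ and its $N$-jet at one point, and is locally bounded in terms of
these data. It continues analytically wherever $H$ and $R$ do. It is a
quasipolynomial in a coordinate if $H$ and $R$ are. For an integral, $F_N$ is
polynomial in $\x$.

Lattice translations, combined with gauge transformations, therefore act on the
integrals of bounded order by commuting unipotent operators. Hence there is a
nontrivial integral $F$ which is fixed modulo polynomials in $H$. It differs from an
invariant operator by $x\Phi_1(H)+y\Phi_2(H)$. By (\ref{top}), $F_N$ has constant
coefficients. Subtracting a polynomial in $H$, we may assume $\partial_\theta F_N\ne0$.

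\medskip
\noindent{\bf Nonzero flux.} Take $F$ real. The nonperiodic part of $F_{N-1}$ is
$(e\cdot\x)|\pi|^{N-1}$. If $B$ has nonzero mean, averaging (\ref{top}) gives
$N=2r+1$ and, after a rotation and scaling, $F_N=\pi_2|\pi|^{2r}$. The Fourier
component $k$ of (\ref{top}), evaluated at $\pi\perp k$, shows that $B=B(x)$. In a
gauge independent of $y$ the operator $\tilde F=F-p_2H^r$ is again fixed modulo
polynomials in $H$. So $\tilde F_{2r}$ is constant, and
$$
\pi\cdot\nabla\tilde F_{2r-1}-B\,\partial_\theta\tilde F_{2r}=V_y|\pi|^{2r}.
$$
The same Fourier argument gives $V_y=0$, which is case (a).

\medskip
\noindent{\bf Zero flux.} From now on $B$ has zero mean. There are finitely many
lines of the dual lattice on which $\partial_\theta F_N(k^\perp)=0$. Let $\ell_j$ be
unit vectors along them, called {\it directions}, and put $z_j=\ell_j\cdot\x$.
Equation (\ref{top}) gives
\begin{equation}\label{FN1}
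B=\sum b_j''(z_j),\qquad
F_{N-1}=\partial_\theta F_N\sum\frac{b_j'}{\ell_j\cdot\pi}+{\rm const},
\end{equation}
with periodic $b_j$ of zero mean. We use the vector potential $\sum b_j'\ell_j^\perp$
and call the direction $j$ {\it magnetic} if $b_j\ne0$. Put
$$
\sigma_{ij}=(\ell_i\times\ell_j)^{-2},\qquad
\psi_j=\sum_{i\ne j}\sigma_{ij}b_i,\qquad \chi_j=\sum_{i\ne j}\sigma_{ij}^2b_i .
$$

\begin{lemma}
There are periodic functions $V_j(z_j)$ and $G_j(z_j)$ such that
\begin{equation}\label{V}
V=\Delta\sum_{i<j}\sigma_{ij}b_ib_j+\sum V_j,
\end{equation}
\begin{equation}\label{E}
\sum_j\Big[\ell_j\cdot\nabla\Big(\tfrac12\psi_j^2b_j'+W_j\psi_j+\tfrac32U_j\chi_j\Big)
-b_j'^2\psi_j\Big]=\sum G_j .
\end{equation}
Here $W_j$ and $U_j$ are periodic, and $W_j'-V_j$, $U_j'-b_j'^2$ are constants.
\end{lemma}

The proof is in Appendix A. It uses neither reality nor the normalisation of $b_j$.

When one direction, say 1, is singled out, we drop its index and use Cartesian
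coordinates $z=z_1$ and $y$. We orient the other $\ell_j$ so that $z_j=s_j(y+t_jz)$
with $s_j>0$, and write $\sigma_j=\sigma_{1j}=s_j^{-2}$. Direction $j$ is
{\it oblique} to 1 if $t_j\ne0$. Equation (\ref{E}) becomes
\begin{equation}\label{face}
\tfrac12\psi^2b''+R_1b'+R_2b+R_3+\big(W\psi+\tfrac32U\chi\big)_z-b'^2\psi
+bb'\chi_z+\tfrac12b^2\Delta\chi=G(z).
\end{equation}
The coefficients involve the other directions only:
$$
R_1=\sum s_jt_j\sigma_jW_j+\dots,\qquad R_2=\sum\sigma_jW_j'+\dots,
$$
where the dots are quadratic in the $b_j$. The term $R_3$ consists of the $G_j$,
terms bilinear in $W_j,b_i$, and terms cubic in the $b_j$.

By the {\it mode} $n$ of a function we mean its Fourier coefficient in $y$. It is
periodic in $z$ up to an exponential factor depending on $n$ only, which plays no
role. A {\it rational} function of $z$ will mean a ratio of trigonometric
polynomials. The mode $n$ of a function of $z_j$ is a multiple of $e^{int_jz}$. We
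record three simple facts.

\medskip
\noindent(S) For large $|n|$ these exponents are far apart. So a linear relation
between such modes, with fixed rational coefficients, splits into one relation for
each $j$.

\noindent(R) Let $f_i(z_i)$ and $f_j(z_j)$ be real periodic functions with
$t_i\ne t_j$. Suppose $f_i+f_j$ is constant for real $y$ and $z=z_0\notin{\bf R}$,
inside their strips of analyticity. Then both are constant. To see this, compare the
absolute values of the modes $n$ and $-n$.

\noindent(M) If $b$ and the other directions are holomorphic near a point, then so
is $W\psi_y$, by (\ref{face}). If $\psi_y\not\equiv0$, then $W$ is meromorphic there,
with poles only on lines where $\psi_y\equiv0$.

\section{Exponential limits}

The model for $H$ at complex infinity is the classical Hamiltonian
$$
H^\circ=p_1^2+(p_2-\beta)^2+2v,\qquad \beta=\beta_0e^z,\quad v=v_0e^{2z},\quad
(\beta_0,v_0)\ne(0,0).
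$$
It is homogeneous if $p_1$, $p_2$ and $e^z$ have weight 1.

\begin{lemma}
(a) Every holomorphic integral of $H^\circ$ is a polynomial in $H^\circ,p_2$.

\noindent(b) Let $R$ be a polynomial in the momenta whose coefficients are sums of
exponentials $e^{mz+ny}$ with real $m,n$; the sums are finite, or finite in $m$ and
periodic in $y$. Suppose that for some $n\ne0$ the part of highest weight in the
mode $n$ of $R$ is
$$
e^{mz+ny}\big(r(p)+e^zr_1(p)+\dots\big),\qquad m>0,
$$
where $r$ is not divisible by $mp_1+np_2$. Then $\{H^\circ,F\}=DR$ has no polynomial
solution $F$ for any nonzero polynomial $D(H^\circ,p_2)$.
\end{lemma}

\pf
Write $F=A+p_1C$, where $A,C$ are polynomials in $p=p_2$ and $E=H^\circ$. Put
$q^2=E-p^2$ and $Q=q^2+2p\beta-\beta^2-2v$. Then $F$ is an integral when
\begin{equation}\label{AC0}
A_z+(p-\beta)C_y=0,\qquad 2QC_z+Q_zC+2(p-\beta)A_y=0 .
\end{equation}

(a) If $F_y=0$, then $A$ and $QC^2$ do not depend on $z$. Since $Q$ does, unique
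factorisation gives $C=0$. The operator $\partial_y$ is nilpotent on integrals of
bounded order. So any further integral would produce one of the form $yD+A+p_1C$,
with $D\ne0$ and $A,C$ entire functions of $z$. Then
$(C\sqrt Q)_z=-D(p-\beta)/\sqrt Q$. Integrate from a zero of $Q$ far to the left,
then up by $2\pi i$, and back to the translated zero. This gives $Dp/q=0$, a
contradiction.

(b) By (a), $F_y$ contains only the modes of $R$, and in the mode $n$ the solution is
unique. We may therefore assume that $F,D,R$ are homogeneous and $F,R$ have the single
mode $n$. Then $F=e^{mz+ny}(f+e^zf_1+\dots)$, where $2(mp_1+np_2)f=Dr$ at $e^z=0$.
Put $t=m/n$. It follows that $p^2-t^2q^2$ divides $D$ to a higher power than it
divides the pair $A,C$. Cancel the latter power and set $q^2=p^2/t^2$. We obtain a
nonzero solution of (\ref{AC0}), polynomial in $p$, whose exponents in $z$ are all
positive.

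For this solution $A^2-QC^2$ is independent of $z$ and tends to zero as
$z\to-\infty$. Hence $Q$ is a square, $Q=(p/t+t\beta)^2$, and $\beta\ne0$. Now
(\ref{AC0}) gives
$$
A_z/A=\pm\, n(p-\beta)/(p/t+t\beta).
$$
The limits of the right-hand side as $z\to\pm\infty$ have opposite signs, whereas
both limits of $A_z/A$ are positive. This proves the lemma.

\medskip
An {\it acute perturbation} is a nonzero finite sum of terms
$e^{mz+ny}\big(c_1(np_1-mp_2)+c_2\big)$ with $m>0$, $n\ne0$ and constant $c_1,c_2$.
For such $H'$ the equation
\begin{equation}\label{lin}
\{H^\circ,F'\}+\{H',A(H^\circ,p_2)\}=0,\qquad A_{p}\ne0,
\end{equation}
has no solution. Indeed, it reads $\{H^\circ,F'-A_EH'\}=A_pH'_y$, and Lemma 2
applies.

\begin{lemma}
Let $H_i=H_i^0+\varepsilon_iH_i'$ be operators holomorphic in a fixed bidisc, with
Planck constants $\hbar_i\to0$, where $H_i^0=p_1^2+(p_2-\beta_i(z))^2+2v_i(z)$ and
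$H_i'$ has order at most one. Suppose $0\ne\varepsilon_i\to0$, $H_i^0\to H^\circ$, and
$H_i'$ tends to an acute perturbation. Then the $H_i$ cannot all have nontrivial
integrals of order $\le N$.
\end{lemma}

\pf
Choose integrals $F_i$ whose jets at the centre have norm one and are orthogonal to
the jets of the powers of $H_i$ of order $\le N$. A subsequence converges to a
nontrivial integral $A(H^\circ,p_2)$. Write $F_i=A_i(H_i^0,p_2)+\varepsilon_iF_i'$,
with the jet of $F_i'$ orthogonal to those of the polynomials in $H_i^0,p_2$ of order
$\le N$. Then $\{H_i^0,F_i'\}+\{H_i',F_i\}=0$. If the jets of $F_i'$ were unbounded,
a normalised limit would contradict Lemma 2(a). So a limit of the $F_i'$ solves
(\ref{lin}), which is impossible.

\medskip
For trigonometric polynomials we also use an algebraic form of this limit. Give the
momenta weight 1, the coordinates weight 0, and $e^{ik\cdot\x}$ a weight linear in
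$k$. Suppose that $H$ involves finitely many weights, the highest being 2. The
bracket lowers weight by one, and on leading parts it is the Poisson bracket. If a
homogeneous symbol commutes with the leading part of $H$, its term of highest degree
in $p$ is polynomial in $\x$, so its weight equals its degree. In particular, $F$ has
weight $N$, and its leading part is a nontrivial classical integral of the leading
part of $H$.

Suppose now that $B=b''(x)+c''(y)$, where both axes are among the directions and $b$
or $c$ may vanish. By (\ref{V}),
$$
2V=2b''c+2bc''-b'^2-c'^2+u_1(x)+u_2(y)+2V_*,
$$
where $V_*$ has zero mean and collects the directions oblique to the axes. Put
$$
{\cal T}=b^2c''+b''c^2+bu_2+u_1c .
$$

\begin{lemma}
Let $b,u_1,V_*$ be trigonometric polynomials. Suppose that, when $e^{imx}$ has weight
$m/m_0$ with $m_0>0$ and functions of $y$ have weight 0, the leading part of $H$ is
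$H^\circ$ with $e^z=e^{im_0x}$. Then $V_*=0$ and ${\cal T}_{xy}=0$.
\end{lemma}

\pf
For $K=p_2^2+2c'p_1+2bc''+u_2$ one finds, for any $\hbar$,
$$
R=\{H,K\}=-2{\cal T}_{xy}-4p_2\partial_yV_*-4c'\partial_xV_* .
$$
Assume $R\ne0$. By reality the highest $x$-frequency of $V_*$, or of ${\cal T}_{xy}$,
is positive whenever that function is nonzero. So, after a complex homothety, the
leading part $R^\circ$ satisfies the hypothesis of Lemma 2(b).

The leading part of $K$ is $p_2^2$. Hence $K$ has a square root $P=p_2+\dots$ among
the series of decreasing weight whose terms are Laurent polynomials in $p_2$. Let
$A(H^\circ,p_2)$ be the leading part of $F$, and put $F'=F-A(H,P)$. The leading part
of $\{H,F'\}$ is $-A_pR^\circ/2p_2$; let $w$ be its weight. As long as $F'$ has weight
greater than $w+1$, its leading part commutes with $H^\circ$, and we remove it by
subtracting a polynomial in $H,P^{\pm1}$. This polynomial has weight less than $N$, so
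the leading part of $\{H,F'\}$ does not change. The weights form a discrete set.
After finitely many steps, and multiplication by a power of $p_2$, we contradict
Lemma 2(b). So $R=0$, which proves the lemma.

\begin{lemma}
Let all $b_j$, $j\ne1$, be trigonometric polynomials, and let some $b_j$ or $V_j$,
$j\ne1$, be nonconstant. Then $b=b_1$ is rational. If all $V_j$, $j\ne1$, are
trigonometric polynomials, so is $b$.
\end{lemma}

\pf
Suppose some $V_j$ has infinitely many modes. For large $|n|$ the mode $n$ of
(\ref{face}) says that $R_{1,n}b'+R_{2,n}b$ is a trigonometric polynomial. If $b$ is
not rational, then $R_{2,n}=\rho R_{1,n}$ with a rational $\rho$ independent of $n$.
By (S), $in\sigma_j=\rho t_j$ for infinitely many $n$, which is absurd.

Otherwise give $e^{iny}$ weight $n/n_0$, where $n_0$ is the least number such that
the $y$-frequencies of all $b_j$ and $V_j$ are at most $n_0$ and $2n_0$, respectively.
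Let $H_0$ be the leading part of $H$, and order the directions present in it by $t_j$.

We claim that the magnetic directions of $H_0$ are extreme, and that if there are
none then all its directions are extreme. Let $j$ violate this. Its frequency vector
makes an acute angle with that of an extreme direction $d$. Translate $H_0$ by large
imaginary vectors orthogonal to $\ell_d$, so that the other directions decay. The
most slowly decaying terms come from $j$ or from directions between $d$ and $j$. They
form an acute perturbation, contrary to Lemma 3.

The mode $2n_0$ of (\ref{face}) is the linear equation
$$
\tfrac12\psi_{n_0}^2b''+R_{1,2n_0}b'+R_{2,2n_0}b=\mbox{trigonometric polynomial}.
$$
By the claim, its first nonzero coefficient is a sum of at most two exponentials, or
the square of such a sum. Its zeros thus lie on one horizontal line. As $b$ is real
and analytic on the real axis, it is entire. This coefficient also contains the
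highest or the lowest frequency occurring on the left-hand side. So $b$ grows at most
exponentially in one half-plane, and by reality in both. Hence it is a trigonometric
polynomial.

\section{Growth at infinity}

Suppose that some $b_j$, $j\ne1$, has infinitely many modes. Regard $\psi,\chi,\dots$
as vectors of their nonzero modes over the field of rational functions. By (S) and a
comparison of the powers of $n$, the vector $\Delta\chi$ is not a combination of
$\psi,\psi_z,\chi,\chi_z$, and $\psi$ is not a combination of $\psi_z,\chi_z$. Hence
(\ref{face}) implies
\begin{equation}\label{KO}
\begin{array}{c}
b^2=r_2b''+r_1b'+r_0b+r,\\[1mm]
W'=\tilde r_2b''+\tilde r_1b'+\tilde r_0b+\tilde r+\rho\, b'^2+\tilde\rho\, b^2 .
\end{array}
\end{equation}
Here $\rho,\tilde\rho$ are rational. The other coefficients are rational combinations
of $1$ and finitely many modes of $\psi^2,R_1,R_2,R_3$, respectively.

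We shall use an estimate of Keller--Osserman type. Let a continuous function $f\ge0$
on a closed unit ball satisfy $f(z)^2\le Kh^{-2}\sup_{|z'-z|\le h}f(z')+K'$ for all
admissible $h$. Then at the centre
\begin{equation}\label{iter}
f\le16K+\sqrt{K'} .
\end{equation}
To see this, maximise $d^2f$, where $d$ is the distance to the boundary, and take
$h=d/2$.

Let ${\cal M}$ be the field of periodic meromorphic functions of one variable. Fix
$\gamma\in(0,1)$ with $|\ell_i\cdot\ell_j|\le\gamma$ for $i\ne j$.

\begin{lemma}
Let there be at least two magnetic directions, one of them with entire $b_j$. Let all
$b_j,V_j$ be meromorphic, except that for one $j$ they may be algebraic over
${\cal M}$. Suppose all their singularities lie in a horizontal strip. Then each
$\max(|b_j|,|V_j|^{1/2})$ has finite exponential type. If the direction $d$ has the
greatest type, then no magnetic direction with entire $b_j$ is oblique to $d$.
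\end{lemma}

\pf
Outside the strip there are finitely many branches, all periodic for a sublattice.
The integral continues to the corresponding tubes in ${\bf C}^2$, and Lemma 1 holds
there. Let $L(T)$ be the logarithm of the largest value of $|b_j|$, $|V_j|^{1/2}$ on
$|\im z_j|=T$, over all $j$ and all branches. For large $T$ it is convex, and
$L\ge cT$ with $c>0$.

If all $b_j$, $j\ne1$, are trigonometric polynomials, then $b_1$ is rational by
Lemma 5. A nonzero mode of (\ref{face}) then expresses $W_1$ through primitives of
rational functions, so direction 1 has finite type. Otherwise we apply (\ref{iter})
to (\ref{KO}). In both cases, on $|\im z|=T$,
\begin{equation}\label{bound}
|b_1|+|V_1|^{1/2}\le e^{CT}\big(M^2+\sqrt{MM'}\big),
\end{equation}
where $M$ and $M'$ bound $1+|b_j|$ and $1+|V_j|$, $j\ne1$, for
$T-3\le|\im z|\le T+3$ and $y$ near the real axis. Thus
$L(T)\le C(T+L(\gamma T+4))$, and so $L(2T)\le CL(T)$.

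For each branch $f$ of $b_j$ or $V_j$ in a half-plane we may therefore assume that,
along a sequence $T\to\infty$, the limit
$$
e_f(s)=\lim L(T)^{-1}\log^+\sup_{|\im z|=sT}|f|,\qquad 0<s<2,
$$
exists. These functions are convex, and $e_{b_j}\le s$, $e_{V_j}\le2s$ for $s\le1$.
Let $d$ be a direction, with a choice of branch, for which
$e=\max(e_{b_d},\frac12e_{V_d})$ equals 1 at $s=1$. Put $\gamma_j=|\ell_j\cdot\ell_d|$.
We claim that
\begin{equation}\label{zero}
e_{b_j}(\gamma_j)=0\quad\mbox{for all $j$ oblique to $d$.}
\end{equation}

Suppose not. Choose $s$ close to 1 such that $e$ and all $e_f$ are differentiable at
$s$ and at the points $\gamma_js>0$. Put $\nu=L(T)/T$. Using supremum norms on the
torus $\im\x=\pm sT\ell_d$, put
$$
\Lambda=\max\big(\nu\|b_d\|,\|V_d\|^{1/2}\big),\qquad
\Gamma=\max_{j\ {\rm oblique}}\big(\nu\Lambda\|b_j\|,\|V_j\|\big).
$$
The ratios $\Lambda/\Gamma$, $\Gamma/\Lambda^2$ and $\|b_j\|/\Lambda$, $j\ne d$, are
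exponentially small in $L$, whereas $c\le\nu\le L$. The two functions which realise
$\Lambda$ and $\Gamma$ depend on different variables, so they attain their norms at a
common point. Take this point as origin, measure lengths in units of $i/\nu$, and
measure momenta in units of $\Lambda$. The Planck constant then tends to zero.

The slopes of convergent convex functions converge wherever the limit is
differentiable. So, along a subsequence, each $f/\|f\|$ with $e_f>0$ tends to an
entire function bounded by $|e^{\kappa\zeta}|$. Here $\zeta$ is its rescaled argument
and $\kappa=e_f'>0$. By Liouville's theorem the limit is a multiple of
$e^{\kappa\zeta}$. If both $b_d$ and $V_d$ contribute, their exponents are in the
ratio $1:2$, because $e$ is differentiable. Hence direction $d$ yields $H^\circ$, up
to a homothety.

Divide the rest of $H$ by $\Gamma$. The direction orthogonal to $d$ and the terms
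quadratic in $b_j$, $j\ne d$, disappear in the limit, and what remains is an acute
perturbation. This contradicts Lemma 3 and proves (\ref{zero}).

If $L(T)/T\to\infty$, then (\ref{bound}) for the direction $d$ and (\ref{zero}) give
$1\le\gamma$. So $L(T)=O(T)$. Then $e_{b_j}>0$ for every nonzero entire $b_j$, and
(\ref{zero}) gives the last assertion.

\section{Singular lines and separation of the magnetic field}

Let $f_j$ denote the collection $(b_j,W_j,U_j,G_j)$. Suppose that $f_1$ has been
continued to a disc $D$ and has a single singular point $z_0$ on $\partial D$. Suppose
also that the other $f_j$ are holomorphic near $\bar D\times\{y_0\}$. Let $d(z)$ be
the distance to $\partial D$. We call the singularity {\it weak} if $d^2V_1$ is
bounded and $d\,b'\to0$ as $d\to0$, and {\it strong} otherwise. This depends on $f_1$
and $D$ only.

For oblique $j$ let $j^*$ be its mirror image, $t_{j^*}=-t_j$. We put $b_{j^*}=0$ if
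this direction is absent.

\begin{lemma}
At a weak singularity, $\psi_y=0$ on the line $z=z_0$. At a strong singularity,
\begin{equation}\label{mirror}
b_j'+b_{j^*}'=c_j\quad\mbox{on the line $z=z_0$, for every oblique $j$},
\end{equation}
where the constants $c_j$ do not depend on $z_0$ or on the branches.
\end{lemma}

The proof is in Appendix B.

\begin{theorem}
There are at most two magnetic directions. If there are two, they are orthogonal.
\end{theorem}

\pf
Assume the contrary. Then every direction has a magnetic direction oblique to it.

\medskip
\noindent{\bf Continuation.} Neither relation of Lemma 7 holds identically in $z_0$,
so they hold at isolated points only. Apply the lemma inside discs of convergence. We
see that $f_1$ continues along any path avoiding these points, provided the other
$f_j$ continue along some lift of the path to ${\bf C}^2$.

If the lift is parallel to $\ell_1$, the other variables run through paths shorter by
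the factor $\gamma$ at least. By induction on the length, each $f_j$ continues along
almost every small translate of any polygonal path starting on the real axis. An
arbitrary polygonal path can now be lifted with a generic constant $y$. So $f_1$
continues without restriction in a neighbourhood of that path with finitely many
points removed. Thus all singularities are isolated.

\medskip
\noindent{\bf Case 1: no $b_j'$ has a branch point.} By the monodromy theorem all
$b_j'$ are single-valued. If they have singularities, take one, $z_0$, nearest to the
real axis, say of $b_1'$. Since $(z-z_0)b_1'$ does not tend to zero, the singularity
is strong for a suitable disc. For real $y$ the other $b_j$ stay inside their strips
of analyticity on $z=z_0$. So (\ref{mirror}) and (R) force all oblique $b_j$ to
vanish, which is false.

Hence all $b_j$ are entire. By (M) the $V_j$ are meromorphic, with poles at zeros of
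trigonometric polynomials. This contradicts Lemma 6.

\medskip
\noindent{\bf Case 2: $b_1'$ has a branch point.} Suppose $f_i$, $i\ne1$, has a
singular point. Use $z_1,z_i$ as coordinates in ${\bf C}^2$. We can reach the singular
line of $f_i$ by two generic paths which differ only by a small loop around the branch
line of $b_1'$. The two continuations differ in $f_1$ alone, and the same relation of
Lemma 7 holds for both. That relation therefore cannot contain $b_1'$. This is
possible only if $\ell_i\perp\ell_1$ and the singularity is strong.

So all $f_j$ oblique to 1 are entire. By (\ref{mirror}) and (R), neither direction 1
nor the orthogonal direction has a strong singularity off the real axis. Hence all
$f_j$, $j\ne1$, are entire, and the singularities of $f_1$ on the boundary of its
strip are weak. There $\psi_y=0$, so by (R) there are at least three magnetic
directions besides 1.

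By Lemma 5 some $b_j$, $j\ne1$, has infinitely many modes, so (\ref{KO}) holds over
${\cal M}$. Moreover, $\psi^2$ is not a combination of
$1,\psi,\psi_z,\chi,\chi_z,\Delta\chi$ over ${\cal M}$. Indeed, fix a generic value of
$\im z$, and let $f(T)$ be the $L^2$ norm of $\psi$ on the torus $\im y=T$. By
Parseval's identity it is comparable with the largest norm of the $b_j$, $j\ne1$. Such
a combination would give $f(T)^2\le Ch^{-2}\sup_{|T'-T|\le h}f(T')+C$. By
(\ref{iter}) $f$ would be bounded, which is false.

It follows from (\ref{face}) that $b''$ is a combination of $1,b,b'$ over ${\cal M}$.
By (\ref{KO}), $b^2=m_1b'+m_0b+m$ with coefficients in ${\cal M}$. If $m_1\ne0$,
differentiation gives $b''=2b^3/m_1^2+\dots$, and hence a cubic equation for $b$. In
either case $b$ is algebraic over ${\cal M}$, and by (\ref{KO}) so is $V_1$. By
Lemma 7 their singularities are zeros of trigonometric polynomials.

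Lemma 6 now applies. Among three magnetic directions with entire $b_j$, one is oblique
to $d$. This contradiction proves the theorem.

\section{Determination of the potential}

We complete the proof of Theorem 1.

\medskip
\noindent{\bf One magnetic direction.} Let it be direction 1, and suppose that some
$V_j$, $j\ne1$, is nonconstant. We derive a contradiction, so that (a) holds. The mode
$n$ of (\ref{face}) reads
$$
\sum w_je^{int_jz}(t_jb'+in\sigma_jb)=\sum g_je^{int_jz},
$$
where $w_j/s_j$ is the Fourier coefficient of $W_j$. Fix a frequency $m\ne0$ of $b$,
choose $j$ with the largest $|w_j|$, and take the coefficient of $e^{i(nt_j+m)z}$. For
large $|n|$ the $j$-th term dominates, since the Fourier coefficients of $b$ decay
rapidly. So $w_j=0$. Thus the $V_j$, $j\ne1$, are trigonometric polynomials, and by
Lemma 5 so is $b$.

Let $H_0$ be as in the proof of Lemma 5. If its only direction is orthogonal to 1,
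Lemma 4 with the axes interchanged gives $b'V_y=0$, a contradiction. Otherwise $H_0$
has an extreme direction $d$ for which $t_d$ is either largest and positive, or
smallest and negative.

Write $H=H^++H^-$ with $H^-=-2b'p_2$, and $F=F^++F^-$, where $F^+$ has the parity of
$N$ in $p$. Then $\{H^+,F^-\}+\{H^-,F^+\}=0$. The weight of $F^-$ is at most $N-1$,
since otherwise its leading part would commute with $H_0$ and have weight greater than
its degree. Hence
$$
\{H_0,F^1\}+\{H^-,F^0\}=0,
$$
where $F^0$ is a nontrivial integral of $H_0$ of degree $N$, and $\deg F^1<N$.

Now add $\delta(k_z-t_dk_y)$ to the weight of $e^{ik\cdot\x}$, where $\delta$ has the
sign of $t_d$, and take leading parts in the same way. Only direction $d$ survives in
$H_0$. The surviving harmonic of $H^-$ makes an acute angle with it. We obtain
(\ref{lin}), a contradiction.

\medskip
\noindent{\bf Two magnetic directions.} Now $B=b''(x)+c''(y)$ with $b,c$ nonconstant.
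It suffices to prove that $V_*=0$ and ${\cal T}_{xy}=0$. Indeed, apply to ${\cal T}$ a
functional in $y$ which annihilates $1$ and $c$ but not $c^2$. This shows that $b''$
is a quadratic polynomial in $b$, and similarly for $c$. The coefficient of $b^2c^2$
then gives (\ref{F2}). The remaining terms give $u_1=-\rho_2b^2+\epsilon b$ and
$u_2=-\rho_1c^2-\epsilon c$ up to constants, which is (\ref{F1}).

The set of $\im\x$ for which all $f_j$ are within their strips of analyticity is a
convex polygon, possibly unbounded. It coincides with the rectangle defined by $b$ and
$c$ alone. For otherwise one of its sides would pass through that rectangle, and (M)
would give $\psi_y=0$ on a nonreal line, contrary to (R).

If $b$ and $c$ are entire, so are all $f_j$. By Lemma 6 all $b_j,V_j$ are
trigonometric polynomials, and the greatest type occurs only on the axes. Lemma 4
finishes this case.

Let $b$ have a singular point $x_0$ on the boundary of its strip. Equation
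(\ref{face}) becomes
$$
\tfrac12c^2b''+\tfrac12c''b^2+(\tfrac12u_1+{\rm const})\,c+R_1b'+R_2b+R_3=G(x),
$$
where the $R_i$ are holomorphic near $x_0$ for real $y$. If $c^2$ were independent of
$1,c,c''$, then $b$ would satisfy a linear equation regular at $x_0$. So $c$ satisfies
(\ref{F2}) with $\alpha\ne0$. It is then an elliptic function with a rectangular
lattice and principal parts $-6/(\alpha(y-y_0)^2)$. By symmetry $b$ is of the same
kind, and the poles of order four at $x_0$ show that it satisfies (\ref{F2}) with the
same $\alpha$. Equation (\ref{E}) reduces to
\begin{equation}\label{red}
\sum_{j\ {\rm oblique}}\ell_j\cdot\nabla(W_j\psi_j)+P(x)c+\tilde P(y)b=\sum G_j,
\end{equation}
where $2P=u_1+\rho_2b^2$ and $2\tilde P=u_2+\rho_1c^2$.

If all functions in (\ref{red}) are meromorphic for $|\im z|<T$, then (\ref{red}) and
(M) extend them to $|\im z|<T/\gamma$. So they are meromorphic in ${\bf C}$. For
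$\ell_j=(\cos\vartheta,\sin\vartheta)$ we have
$\psi_j=b/\sin^2\vartheta+c/\cos^2\vartheta$. If this is constant on a line
$z_j={\rm const}$, the double poles cancel, which forces $t_j=\pm1$. The tangential
derivative of $\psi_j$ then vanishes on the line to the first order only, because
$b''-c''=2b''\not\equiv0$ there. So $W_j$ is entire for $t_j\ne\pm1$ and has at most
simple poles for $t_j=\pm1$.

At any pole $x_0$ of $b$, the coefficient of $(x-x_0)^{-3}$ in (\ref{red}) shows that
$R_1=\sum s_jt_j\sigma_jW_j$ is a combination of $1$ and $c(y)$. It has no double
poles, so it is constant. Thus $\partial_yR_1=0$ on all lines $x\in x_0+\omega{\bf Z}$,
where $\omega$ is the imaginary period of $b$.

The difference between the shift of $x$ by $\omega$ and the shift of $y$ by
$t_l\omega$ annihilates $W_l$. It multiplies the mode $n\ne0$ of $W_j$, $j\ne l$, by
$e^{int_j\omega}-e^{int_l\omega}\ne0$. Applying these operators for all $l\ne j$, we
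see that every entire oblique $W_j$ is constant. The two remaining ones are constant
by (R). So $V_*=0$.

Finally, (\ref{red}) now gives $\hat P(m)\hat c(n)+\hat b(m)\hat{\tilde P}(n)=0$
outside finitely many lines through the origin. Both $b$ and $c$ have infinitely many
harmonics. Fixing one $n$ with $\hat c(n)\ne0$, we get $\hat P(m)=\lambda\hat b(m)$ for
large $|m|$. This gives $\hat{\tilde P}(n)=-\lambda\hat c(n)$ for all $n\ne0$, and then
$\hat P(m)=\lambda\hat b(m)$ for all $m\ne0$. Hence ${\cal T}_{xy}=0$.

Conversely, $p_2$ is an integral in case (a), and the operator $K$ of Lemma 4 is an
integral in case (b). Theorem 1 is proved.

\medskip
\noindent{\bf Remark.} Reality is essential to the argument. For three unit vectors
with zero sum, $b_j=e^{iz_j}$ and $V_j=-\frac23b_j'^2$ solve (\ref{E}). Analyticity is
needed to start the continuation, and we make no claim for merely smooth fields.

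\section{Appendix A: proof of Lemma 1}

Let ${\bf t},{\bf s}$ be a positive orthonormal frame with
$c_j=\ell_j\cdot{\bf t}\ne0$ for all $j$. Put $d_j=\ell_j\cdot{\bf s}$ and
$\varphi=\sum b_j'/c_j$, so that $\partial_{\bf t}\varphi=B$. For periodic $S$ the
formula
$$
\pi=w\,{\bf t}-\varphi\,{\bf s}+w^{-1}\nabla S
$$
defines a Lagrangian graph. Let $h$ and $f$ be the restrictions of the symbols $H$ and
$F$ to it. Then
$$
h=w^2+h_0+w^{-1}h_1+\dots,\qquad h_0=\varphi^2+2\partial_{\bf t}S+2V,\qquad
h_1=-2\varphi\,\partial_{\bf s}S .
$$
The expression $H_p\cdot\nabla f-F_p\cdot\nabla h$ is the Poisson bracket of $H$ and
$F$, so it equals minus the quantum correction. This correction is $O(w^{N-2})$. Its
leading coefficient is linear in the $b_j$, and so has spectrum on the lines
${\bf R}\ell_j$.

Suppose that $h_i$ is constant for $i<r$, where $r$ is 0 or 1. The coefficients of
$w^{N-1},\dots,w^{N-1-r}$ in $f$ are successively annihilated by $\partial_{\bf t}$.
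They are periodic up to linear functions independent of ${\bf t}$. Since ${\bf t}$ is
arbitrary, they are constant. Now take the next order, and its Fourier component $k$
outside the lines ${\bf R}\ell_j$, with ${\bf t}\perp k$. We get
$\partial_\theta F_N({\bf t})\,\hat h_r(k)=0$, that is, $\hat h_r(k)=0$.

The identity $c_i^2+c_j^2-2(\ell_i\cdot\ell_j)c_ic_j=\sigma_{ij}^{-1}$ gives
$$
\tfrac12\varphi^2+\Delta\sum_{i<j}\sigma_{ij}b_ib_j
=\partial_{\bf t}\sum\frac{b_j'\psi_j}{c_j}+\sum\frac{b_j'^2}{2c_j^2}.
$$
So $r=0$ yields (\ref{V}). Moreover, $h_0$ is constant for
$$
S=-\sum\frac1{c_j}\Big(b_j'\psi_j+W_j+\frac{U_j}{2c_j^2}\Big).
$$
Let ${\cal E}$ be the left-hand side of (\ref{E}). It remains to check that
$\varphi\,\partial_{\bf s}S$ and $\partial_{\bf s}{\cal E}$ have the same Fourier
component $k$. We compare their symbols on exponentials whose total exponent is
$K\,{\bf s}\cdot\x$.

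For two directions $j,i$ with exponents $m,n$ we have
$m\ell_j+n\ell_i=K{\bf s}$. With $\sigma=\sigma_{ij}$ this gives
$$
mn=-\sigma c_ic_jK^2,\qquad K^2-2d_jKm+m^2=n^2=\sigma c_j^2K^2 .
$$
On $W_jb_i$ the symbol of $\varphi\,\partial_{\bf s}S$ is
$-d_jmn/(c_ic_j)=\sigma d_jK^2$, as required. On $b_jb_jb_i$ let $m=m'+m''$ and
$\mu=m'm''$. The symbol is
$$
-\sigma\frac{m'}{c_j}(K-d_jm')\Big(\frac{m''}{c_j}+\frac n{c_i}\Big)
-\frac{d_jn\mu}{2c_ic_j^3}.
$$
After symmetrisation in $m',m''$ it becomes
$\sigma^2K^2\big(\frac12d_in+\frac32d_j\mu/m\big)-\sigma K\mu$, as required.

For three distinct directions with exponents $m_j$ put $\tau_j=c_jm_j$ and
$u_j=d_j/c_j$. Then $\sum\tau_j=0$, $\sum\tau_ju_j=K$ and
$\sigma_{ij}=(1+u_i^2)(1+u_j^2)/(u_i-u_j)^2$. The two symbols are
$$
-\sum_{\rm cyc}\sigma_{12}\frac{m_3}{c_3}(K-d_3m_3)
\Big(\frac{m_1}{c_1}+\frac{m_2}{c_2}\Big)
\qquad{\rm and}\qquad K^2\sum_{\rm cyc}d_1m_1\sigma_{12}\sigma_{13}.
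$$
Their difference is
$$
-\tau_1\tau_2\tau_3\prod(1+u_j^2)\sum_{\rm cyc}
\frac{(1+u_1^2)(u_2+u_3)}{(u_1-u_2)(u_1-u_3)} .
$$
The last sum is the second divided difference of $(1+u^2)(u_1+u_2+u_3-u)$, which
vanishes.

\section{Appendix B: proof of Lemma 7}

\noindent{\bf Weak singularities.} Suppose that $\psi$ is not constant on $z=z_0$.
Write (\ref{face}) at three values of $y$ with distinct $\psi$, and solve for
$b'',W',G$. Together with $U'=b'^2+{\rm const}$ this is a polynomial system of
ordinary differential equations, regular at $z_0$. Along the radius to $z_0$ we have
$b'=o(1/d)$ and $b=o(1/d)$. So $Y=1+|b|+|b'|+|U|+|W|$ satisfies $|Y'|\le o(1/d)Y$, and
$Y=O(d^{-1/4})$. Then $|Y'|\le CY^2$ is integrable. The solution is bounded and
extends to $z_0$, a contradiction.

\medskip
\noindent{\bf Strong singularities.} Use a gauge $\pi_1=p_1$, $\pi_2=p-a$, where
$p=p_2$ and $a-b'$ is holomorphic near $\bar D\times\{y_0\}$. Write $F=A+Cp_1$, where
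$A$ and $C$ are differential operators in $y$ which depend polynomially on $H$, placed
on the right. Replace $H$ by a parameter $E$, and put $Q=E-(p-a)^2-2V$. The
commutativity conditions become
\begin{equation}\label{AC}
2A_z=\{Q,C\}+i\hbar C_{zz},\qquad 2C_zQ+CQ_z=\{Q,A\}+i\hbar A_{zz}.
\end{equation}
Put $q^2=E-p^2$. Expand the symbols by degree in $(p,q)$: $Q=q^2+Q_1+Q_2$,
$A=\sum A_k$, $C=\sum C_k$, where $Q_k,A_k,C_k$ have degrees $2-k$, $N-k$, $N-1-k$.
The terms $A_0$ and $C_0$ are constant. Let $r=0$ if $C_0\ne0$, and $r=1$ otherwise.
For $r=1$, formula (\ref{FN1}) gives
\begin{equation}\label{C1}
C_1=p\,\partial_pA_0\sum_{j\ne1}\frac{b_j'}{s_j(p^2-t_j^2q^2)}+{\rm const},
\end{equation}
where $\partial_p$ is taken at fixed $E$. Hence $C_1$ vanishes on $p=t_jq$ to lower
order than $\partial_pA_0$, unless $b_j'+b_{j^*}'$ takes one particular value $c_j$.

Let $D$ be $|z-z_*|<\rho$, and put $\lambda=\max(|b'|,|V_1|^{1/2})$. If $d\lambda$ is
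unbounded, let $\rho'\uparrow\rho$ and choose $z'$ maximising
$(\rho'-|z-z_*|)\lambda$; the maximum $K$ tends to infinity. Otherwise put
$\rho'=\rho$, $K=\sup d\lambda$, and choose $z'\to z_0$ with $d|b'|$ bounded below. In
both cases $z'\to z_0$. On $|z-z_*|<\rho'$ put $\nu=(\rho'-|z-z_*|)^{-1}$ and
$\Lambda=K\nu$. Then, uniformly,
$$
\nu=O(\Lambda),\quad Q_k=O(\Lambda^k),\quad \partial_yQ_1=O(1),\quad
\partial_yQ_2=-2b''\psi_y+O(\Lambda).
$$

We claim that $A_k,C_k=O(\Lambda^{k-r})$ for $k\ge r$. For $k=r$ the equations do not
involve direction 1, so this is clear. By Cauchy's estimates, $\partial_z$ costs a
factor $\nu$, and $\partial_y$ costs nothing on a smaller disc. So for $k>r$ equations
(\ref{AC}) give, by induction,
$$
(q\partial_z+p\partial_y)(A_k+qC_k)=O(\nu\Lambda^{k-r}).
$$
Integrating along the radii, starting with the highest power of $q$, proves the claim.

Put $z=z'+\zeta/\nu(z')$ and measure $p,q$ in units of $\Lambda=\Lambda(z')$. Along a
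subsequence, $b'/\Lambda\to\beta$ and $V_1/\Lambda^2\to v$ in a half-plane. These
limits are not both zero, and they decay away from the boundary. If
$\kappa=\lim1/K$ is nonzero, then $\beta\ne0$. By the claim we may assume that
$(A-A_0)/\Lambda^{N-r}$ and $C/\Lambda^{N-1-r}$ also converge. The limit $C$ has
$C_r(z_0,y)$ as its part of highest degree. Eliminating $A$ from the limit of
(\ref{AC}), we get, for each $y$,
\begin{equation}\label{lim}
\begin{array}{c}
\frac12(\hbar\kappa)^2C'''+2QC'+Q'C=2r\,\psi_y\,\beta'\,\partial_pA_0,\\[1mm]
Q=q^2+2p\beta-\beta^2-2v-2\kappa\psi\beta' .
\end{array}
\end{equation}
Here the prime is $\partial_\zeta$, and $\psi$ is taken at $z=z_0$.

We need two facts about nonzero polynomial solutions of the homogeneous equation.

\noindent(i) If $\kappa=0$, then $QC^2$ is independent of $\zeta$. Hence so is $Q$, by
unique factorisation.

\noindent(ii) Let $Q=q^2+qP_1+P_2+sP_3$, and suppose there are solutions of bounded
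degree in $q$ for infinitely many values of the parameter $s$. Then $P_3$ is constant.
Indeed, the coefficients of $C$ are found recursively from their values at one point,
polynomially in $s$, and the remaining conditions are linear in these values. So there
is a nonzero solution polynomial in $q$ and $s$. For its highest part with respect to
$\deg q=1$, $\deg s=2$, the product $(q^2+sP_3)C^2$ is independent of $\zeta$, and we
conclude as in (i).

Suppose that $r=0$, or that $\psi_y\equiv0$ on the line. Then (\ref{lim}) is
homogeneous, and $C=0$ by (i), or by (ii) with $s=p$. So $r=0$ is impossible, and
$\psi_y\equiv0$ implies $C_1=0$, which gives (\ref{mirror}).

Finally, let $r=1$ and $\psi_y\not\equiv0$, and suppose that (\ref{mirror}) fails for
some $j$. By (\ref{C1}), for generic $y$ the polynomial $C$ vanishes on $p=t_jq$ to
lower order than $\partial_pA_0$. Cancel the highest power of $p-t_jq$ which divides
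$C$, and restrict (\ref{lim}) to $p=t_jq$. We obtain a nonzero polynomial solution of
the homogeneous equation. If $\kappa=0$, then $\beta$ and $v$ are constant by (i). If
$\kappa\ne0$, then $\beta'$ is constant by (ii) with $s=\psi(z_0,y)$. Both conclusions
contradict the decay and nonvanishing of the limits. This proves (\ref{mirror}).

\end{document}
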